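\documentclass[11pt,leqno]{article}
\usepackage{amsmath, amsthm, amssymb, mathrsfs, times, bm, enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Spec}{\operatorname{Spec}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\aone}{{\mathbb A}^1}
\newcommand{\pone}{{\mathbb P}^1}
\newcommand{\Gm}{{\mathbf G}_{\mathrm m}}
\newcommand{\gm}[1]{{\mathbf G}_{\mathrm m}^{\wedge #1}}
\newcommand{\ho}[1]{\mathscr{H}({#1})}
\newcommand{\hop}[1]{\mathscr{H}_{\bullet}({#1})}
\newcommand{\SH}{\mathscr{SH}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\K}{{\mathbf K}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem{thmintro}{Theorem}
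\newtheorem{questionintro}[thmintro]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{remintro}[thmintro]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{{\bf Smooth models of the remaining motivic spheres}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, over every non-zero commutative ring, which motivic spheres have the $\aone$-homotopy type of a smooth scheme: $S^i_s \wedge \gm{j}$ does so if and only if $1 \leq i \leq j$, or $i = 0$ and $j \leq 1$. This answers a question of Asok, Doran and Fasel, and disproves their non-representability conjecture in every case with $i \geq 1$. The models are explicit hypersurfaces over the integers, and their dimension $i+j$ is the least possible for an affine model. We then treat smash products of spheres with arbitrary smooth affine schemes, and give applications to polynomial maps and to vector bundles.
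\end{abstract}

\begin{footnotesize}
\setcounter{tocdepth}{1}
\tableofcontents
\end{footnotesize}

\section{Introduction}
The purpose of this note is to decide which spheres of the Morel--Voevodsky $\aone$-homotopy category \cite{MV} are smooth schemes up to homotopy. First, we write down a smooth affine hypersurface for each sphere that has a smooth model. Second, we show that the list is complete and that no affine model has smaller dimension. Finally, we examine how far the construction extends beyond spheres, and what it says about maps and bundles.

Motivic spheres are the smash products $S^i_s \wedge \gm{j}$, $i,j \geq 0$, of the simplicial circle $S^1_s$ and the multiplicative group $\Gm$. Smash products are formed in a category of simplicial presheaves, and there is no evident reason for the result to be equivalent to a scheme. Let us call a smooth scheme that is $\aone$-weakly equivalent to a given space a {\em smooth model} of that space. Asok, Doran and Fasel posed the following problem.

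\begin{questionintro}[{\cite[Question 1]{ADF}}]
\label{questionintro:main}
For which pairs $(i,j)$ does $S^i_s \wedge \gm{j}$ admit a smooth model?
\end{questionintro}

Two families of models were known. The quadric $Q_{2j-1} = \{\sum_{l=1}^j x_ly_l = 1\}$ is equivalent to $\A^j \setminus 0$ and thus treats the case $i = j-1$. The main theorem of \cite{ADF} shows that the quadric $Q_{2j} = \{\sum_{l=1}^j x_ly_l = z(1+z)\}$ treats the case $i = j$. The same paper proves that there is no model if $i > j$, and conjectures that there is none if $i < j-1$ \cite[Conjecture 2.3.3]{ADF}; the conjecture also appears in \cite[Remark 4.42]{AE} and \cite[\S 5.2]{ADN}. Subsequently, Asok, Dubouloz and {\O}stv{\ae}r showed that $\pone \wedge X$ has a smooth affine model whenever $X$ is a pointed smooth affine scheme \cite[Theorem 4]{ADO}. Since $\pone$-suspension preserves the difference $j-i$, their theorem does not lead from the known spheres to new ones. Our main result is a complete answer to Question \ref{questionintro:main}.

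\begin{thmintro}[See Theorem \ref{thm:classification}]
\label{thmintro:classification}
Let $k$ be a non-zero commutative ring and $i,j \geq 0$. The sphere $S^i_s \wedge \gm{j}$ has a smooth model over $k$ if and only if
\[
1 \leq i \leq j \qquad \text{or} \qquad (i,j) \in \{(0,0),(0,1)\}.
\]
\end{thmintro}

Thus the conjecture is true for $i = 0$ and false in all of its other cases. To describe the models, define polynomials $f_n \in \Z[z_0,\ldots,z_n]$ by
\begin{equation}
\label{eqn:recursion}
f_0 = z_0, \qquad f_1 = z_0 + z_1 + z_0z_1, \qquad f_n = z_nf_{n-1} + f_{n-2} \quad (n \geq 2).
\end{equation}
For $0 \leq i < j$ set
\[
M_{i,j} := \Spec k[x_1,\ldots,x_i,y_1,\ldots,y_i,z_0,\ldots,z_{j-i}]\Big/\Big\langle f_{j-i} - \sum_{l=1}^i x_ly_l \Big\rangle,
\]
and set $M_{j,j} := Q_{2j}$. All of these schemes are pointed by the origin. Since $f_1 = (1+z_0)(1+z_1) - 1$, the scheme $M_{j-1,j}$ is isomorphic to $Q_{2j-1}$.

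\begin{thmintro}[See Theorem \ref{thm:main} and Proposition \ref{prop:dimension}]
\label{thmintro:main}
Let $k$ be a non-zero commutative ring and $0 \leq i \leq j$. The hypersurface $M_{i,j}$ is smooth of relative dimension $i+j$ over $k$, and there are pointed $\aone$-weak equivalences
\[
M_{i,j} \simeq S^i_s \wedge \gm{j} \quad (i \geq 1), \qquad \Sigma^1_s M_{0,j} \simeq \Sigma^1_s \gm{j}.
\]
Every smooth affine model of $S^i_s \wedge \gm{j}$ has relative dimension at least $i+j$.
\end{thmintro}

The first new case is the affine fourfold
\[
xy = z_0 + z_2(z_0 + z_1 + z_0z_1),
\]
which is a model of $S^1_s \wedge \gm{3}$ over $\Z$. The theorem also settles the stable form of Question \ref{questionintro:main}: the sphere $S^{p,q}$ is the suspension spectrum of a pointed smooth scheme exactly when $0 \leq q \leq p \leq 2q$ (Corollary \ref{cor:stable}).

\begin{remintro}
The proof runs as follows. Although $\gm{j}$ has no smooth model for $j \geq 2$, the hypersurface $M_{0,j}$ has the same simplicial suspension. This is enough, because the $\pone$-suspension of a space depends only on its simplicial suspension, and $\pone$-suspension can be carried out geometrically. Each step of the recursion \eqref{eqn:recursion} is an affine modification in the sense of \cite{KZ}, with contractible center; after one simplicial suspension, it has the effect of smashing with $\Gm$. The recursion is arranged so that each step supplies the center for the next.

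Several ingredients have a history. The geometric $\pone$-suspension is that of \cite{ADF} and \cite{ADO}. Homotopy purity was applied to affine modifications by Dubouloz, Pauli and {\O}stv{\ae}r \cite{DPO} in order to prove contractibility statements, and modifications are interpreted as cell attachments in \cite[\S 2.1]{ADWW}. The recursion is that of Euler's continuants, with different initial terms. The surface $M_{0,2}$ is the cluster variety of type $A_2$, whose cohomology is that of a $2$-sphere with top class of Hodge type $(2,2)$; this fact suggested the construction. See \cite{LS} for the cohomology of cluster varieties and \cite{Hlavinka} for their motives.
\end{remintro}

It is natural to ask whether the theorem of Asok, Dubouloz and {\O}stv{\ae}r continues to hold with the new spheres in place of $\pone$. It does once $i$ is large enough, and over $\Z$ some such restriction is unavoidable.

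\begin{thmintro}[See Theorem \ref{thm:smash} and Proposition \ref{prop:pointcount}]
\label{thmintro:smash}
Let $k$ be a non-zero commutative ring and $X$ a pointed smooth affine $k$-scheme. There is an integer $c$ such that $S^i_s \wedge \gm{j} \wedge X$ has a smooth affine model whenever $c \leq i \leq j$. If $k$ is $\Z$ or a finite field, then $c$ cannot be chosen independently of $X$.
\end{thmintro}

In Section \ref{s:applications} we combine Theorem \ref{thmintro:main} with affine representability. For $1 \leq i \leq j$, every homotopy class from $S^i_s \wedge \gm{j}$ to a split quadric of dimension at least $4$ is then given by a polynomial map, and the abstract clutching construction of \cite{ADF} describes oriented vector bundles on each $M_{i,j}$.

\subsubsection*{Note on prerequisites}
The constructions in Theorems \ref{thmintro:main} and \ref{thmintro:smash} rely only on homotopy purity and formal properties of cofiber sequences. The negative results also use standard facts about \'etale and motivic cohomology. Deeper results enter only in Corollary \ref{cor:stable} and Section \ref{s:applications}.

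\subsubsection*{Preliminaries/Notation}
All rings are commutative, unital and non-zero. We denote by $\Sm_k$ the category of smooth separated $k$-schemes of finite type, by $\ho{k}$ and $\hop{k}$ the unpointed and pointed $\aone$-homotopy categories, and by $\SH(k)$ the $\pone$-stable category; see \cite[Appendix C]{Hoyois} if $k$ is not Noetherian of finite Krull dimension. The symbol $\simeq$ denotes an isomorphism in $\hop{k}$. Our existence statements provide pointed equivalences, while our unstable non-existence statements exclude even unpointed ones. We put $T := \aone/\Gm$, so that $T \simeq \pone \simeq S^1_s \wedge \Gm$. The zero scheme of a tuple of functions $g$ is written $V(g)$.

Base change preserves smooth schemes, smash products and $\aone$-weak equivalences. Our existence theorems involve finitely presented data, so it suffices to prove them over finitely generated $\Z$-algebras. Accordingly, $k$ is assumed Noetherian of finite Krull dimension in Subsections \ref{ss:cofibers} and \ref{ss:modification}. Likewise, a non-existence statement may be checked after base change to a field. Numbered references to \cite{ADF,ADO,ADN,AE,Asok} follow the arXiv versions.

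\section{Geometric models of motivic spheres}
\label{s:spheres}
This section contains the proofs of Theorems \ref{thmintro:classification} and \ref{thmintro:main}. Subsection \ref{ss:cofibers} isolates the consequence of purity on which everything rests. Subsection \ref{ss:modification} gives the inductive step, and Subsection \ref{ss:mij} applies it to $M_{i,j}$. The negative results are in Subsection \ref{ss:nongeometric}.

\subsection{Cofibers and $\pone$-suspension}
\label{ss:cofibers}
For a morphism $\pi: \mathcal{X} \to \mathcal{Y}$ of unpointed spaces, let $C(\pi)$ be the homotopy cofiber of $\pi_+$, i.e., the homotopy pushout of $\ast \leftarrow \mathcal{X} \to \mathcal{Y}$. If $x \in \mathcal{X}(k)$, the same pushout computes the homotopy cofiber of the pointed map $(\mathcal{X},x) \to (\mathcal{Y},\pi(x))$. Consequently,
\begin{equation}
\label{eqn:cones}
C(\pi) \simeq \begin{cases}
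(\mathcal{Y},\pi(x)) & \text{if } \mathcal{X} \text{ is } \aone\text{-contractible},\\
\Sigma^1_s(\mathcal{X},x) & \text{if } \mathcal{Y} \text{ is } \aone\text{-contractible}.
\end{cases}
\end{equation}

Let $P \in \Sm_k$. We say that a tuple $g = (g_1,\ldots,g_m)$ of functions on $P$ is {\em transverse} if $dg_1,\ldots,dg_m$ are linearly independent in the fiber of $\Omega_{P/k}$ at every point of $V(g)$. In that case $V(g)$ is smooth over $k$ of codimension $m$, and $g$ trivializes its normal bundle. Homotopy purity \cite[\S 3 Theorem 2.23 and Proposition 2.17]{MV} therefore gives
\begin{equation}
\label{eqn:purity}
P/(P \setminus V(g)) \simeq T^{\wedge m} \wedge V(g)_+.
\end{equation}
The purity isomorphism is natural for maps of smooth closed pairs that are cartesian and induce isomorphisms on normal bundles; see \cite[Lemma 2.1]{Voevodsky} or \cite[Theorem 2.3.1]{ADO}. The next lemma packages an argument that occurs, in special cases, in \cite{ADF,ADO,DPO}.

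\begin{lem}
\label{lem:comparison}
Let $\pi: P' \to P$ be a morphism in $\Sm_k$, and let $g$ be an $m$-tuple of functions on $P$ such that $g$ and $g \circ \pi$ are both transverse. Put $Z = V(g)$ and $Z' = V(g \circ \pi)$, and let $\pi_Z: Z' \to Z$ be the induced map. If $P' \setminus Z' \to P \setminus Z$ is an $\aone$-weak equivalence, then
\[
C(\pi) \simeq T^{\wedge m} \wedge C(\pi_Z).
\]
\end{lem}

\begin{proof}
Put $U = P \setminus Z$ and $U' = P' \setminus Z'$, and consider the commutative square
\[
\begin{array}{ccc}
U'_+ & \longrightarrow & P'_+ \\
\downarrow & & \downarrow \\
U_+ & \longrightarrow & P_+.
\end{array}
\]
Its total homotopy cofiber can be computed in two ways. Taking vertical cofibers first gives $C(\pi)$, since the left vertical map is an $\aone$-weak equivalence. Taking horizontal cofibers first gives the homotopy cofiber of $P'/U' \to P/U$.

We have $Z' = Z \times_P P'$. In the trivializations given by $g \circ \pi$ and $g$, the map $\nu_{Z'/P'} \to \pi_Z^*\nu_{Z/P}$ of normal bundles is the identity. By naturality, \eqref{eqn:purity} identifies $P'/U' \to P/U$, up to homotopy, with
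\[
\mathrm{id} \wedge (\pi_Z)_+: T^{\wedge m} \wedge Z'_+ \longrightarrow T^{\wedge m} \wedge Z_+.
\]
As smashing with $T^{\wedge m}$ preserves homotopy cofibers, the lemma follows.
\end{proof}

The first application is a case of \cite[Theorem 2]{ADO}. We include the short proof in order to keep track of equations and base-points.

\begin{lem}
\label{lem:suspension}
Let $g = (g_1,\ldots,g_m)$ be a transverse tuple on $\A^N$ with $g(0) = 0$. On $\A^{N} \times \A^m \times \aone$, with coordinates $(z,w,t)$, the tuple $G = (g_1 - tw_1,\ldots,g_m - tw_m)$ is transverse, and for every $t_0 \in k$,
\[
(V(G),(0,0,t_0)) \simeq T \wedge (V(g),0).
\]
\end{lem}

\begin{proof}
We claim that $dt,dG_1,\ldots,dG_m$ are independent at every point of $V(G)$. Modulo $dt$ we have $dG_l = dg_l - t\,dw_l$. At points with $t \neq 0$, these forms are independent because of the terms $t\,dw_l$. At points with $t = 0$ we have $g = 0$, and they are independent because $g$ is transverse. Hence $G$ is transverse, and the function $t$ is transverse on $V(G)$.

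Define $\pi: \aone \to V(G)$ by $t \mapsto (0,0,t)$. The open subscheme $t \neq 0$ of $V(G)$ is $\A^N \times \Gm$, and there $\pi$ restricts to the zero section, which is an $\aone$-weak equivalence. Over $t = 0$, the map $\pi$ is the inclusion of the origin in $V(g) \times \A^m$. Lemma \ref{lem:comparison} and \eqref{eqn:cones} now give
\[
(V(G),(0,0,t_0)) \simeq C(\pi) \simeq T \wedge (V(g) \times \A^m,0) \simeq T \wedge (V(g),0). \qedhere
\]
\end{proof}

\subsection{The induction step}
\label{ss:modification}
From now on, closed subschemes of affine space are pointed by the origin.

\begin{defn}
A pair $(f,g)$ of functions on $\A^N$ vanishing at the origin is {\em admissible} if $f$ is transverse, $(f,g)$ is transverse, and $V(f,g)$ is $\aone$-contractible.
\end{defn}

\begin{prop}
\label{prop:step}
Let $(f,g)$ be an admissible pair on $\A^N$, and let $z$ be a new variable. Then $(f',g') := (zf + g,f)$ is an admissible pair on $\A^{N+1}$, and
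\[
\Sigma^1_s V(f') \simeq \Gm \wedge \Sigma^1_s V(f).
\]
\end{prop}

\begin{proof}
The ideals $\langle f',g' \rangle$ and $\langle f,g \rangle$ of $\O(\A^{N+1})$ are equal. Hence $V(f',g') = V(f,g) \times \aone$, which is $\aone$-contractible. At points of this subscheme,
\[
df' = z\,df + dg \qquad \text{and} \qquad dg' = df
\]
are independent, so $(f',g')$ is transverse. At every other point of $V(f')$, the derivative $\partial f'/\partial z = f$ is non-zero. Thus $f'$ is transverse, and $(f',g')$ is admissible.

Let $\pi: V(f') \to \A^N$ be the projection forgetting $z$. The function $f$ is transverse on $\A^N$ by assumption, and $f \circ \pi$ is transverse on $V(f')$ because $(f',g')$ is transverse. Over the open subscheme $f \neq 0$, the map $\pi$ is an isomorphism, with inverse given by $z = -g/f$. Over $V(f)$, it is the map $V(f,g) \times \aone \to V(f)$. Lemma \ref{lem:comparison} yields
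\[
C(\pi) \simeq T \wedge C\big(V(f,g) \times \aone \to V(f)\big).
\]
The target of $\pi$ is $\aone$-contractible, so the left side is $\Sigma^1_s V(f')$ by \eqref{eqn:cones}. The scheme $V(f,g) \times \aone$ is $\aone$-contractible, so the right side is $T \wedge V(f) \simeq \Gm \wedge \Sigma^1_s V(f)$.
\end{proof}

\begin{cor}
\label{cor:iterate}
Let $(f,g)$ be an admissible pair, let $n \geq 0$, and let $f^{(n)}$ be the first member of the pair obtained from $(f,g)$ by $n$ applications of \textup{Proposition \ref{prop:step}}. For every $i \geq 0$, the polynomial $f^{(n)} - \sum_{l=1}^i x_ly_l$ is transverse, where the $x_l,y_l$ are new variables. Moreover:
\begin{enumerate}[noitemsep,topsep=1pt]
\item $\Sigma^1_s V(f^{(n)}) \simeq S^1_s \wedge \gm{n} \wedge V(f)$;
\item if $i \geq 1$, then $V(f^{(n)} - \sum_{l=1}^i x_ly_l) \simeq S^i_s \wedge \gm{(i+n)} \wedge V(f)$.
\end{enumerate}
\end{cor}

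\begin{proof}
Point (1) and the transversality of $f^{(n)}$ follow from Proposition \ref{prop:step} by induction on $n$. Applying Lemma \ref{lem:suspension} $i$ times, with $m = 1$, shows that $f^{(n)} - \sum_{l=1}^i x_ly_l$ is transverse and that its zero scheme is equivalent to $T^{\wedge i} \wedge V(f^{(n)})$. If $i \geq 1$, then
\[
T^{\wedge i} \wedge V(f^{(n)}) \simeq S^{i-1}_s \wedge \gm{i} \wedge \Sigma^1_s V(f^{(n)}),
\]
so Point (2) follows from Point (1).
\end{proof}

\subsection{On the $\aone$-homotopy type of $M_{i,j}$}
\label{ss:mij}

\begin{thm}
\label{thm:main}
Let $k$ be a ring and $0 \leq i \leq j$. The scheme $M_{i,j}$ is smooth of relative dimension $i+j$ over $k$. If $i \geq 1$, then $M_{i,j} \simeq S^i_s \wedge \gm{j}$. If $i = 0$, then $\Sigma^1_s M_{0,j} \simeq \Sigma^1_s \gm{j}$.
\end{thm}

\begin{proof}
We may take $k = \Z$. The case $i = j$ is \cite[Theorem 2.2.5]{ADF}; it also follows by applying Lemma \ref{lem:suspension} $j$ times to the transverse polynomial $z(1+z)$, whose zero scheme is $S^0_s$.

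Suppose $i < j$. We check that $(f_1,f_0)$ is an admissible pair on $\A^2$. The scheme $V(f_1)$ is given by $(1+z_0)(1+z_1) = 1$, so $1+z_0$ identifies it with $\Gm$ as a pointed scheme, and $\partial f_1/\partial z_1 = 1+z_0$ is a unit on it. Next, $\langle f_1,f_0 \rangle = \langle z_0,z_1 \rangle$, so $V(f_1,f_0) = \Spec k$ is the origin. There, $df_1 = dz_0 + dz_1$ and $df_0 = dz_0$ are independent.

By \eqref{eqn:recursion}, $n$ applications of Proposition \ref{prop:step} turn $(f_1,f_0)$ into $(f_{n+1},f_n)$. Now apply Corollary \ref{cor:iterate} with $n = j-i-1$ and $V(f) = \Gm$. It gives both equivalences, and shows that $M_{i,j}$ is the zero scheme of a transverse polynomial in $2i + (j-i+1) = i+j+1$ variables.
\end{proof}

In particular, the equivalence $\Sigma^1_s Q_{2j-1} \simeq Q_{2j}$ of \cite{ADF} is the last member of a series:
\begin{equation}
\label{eqn:series}
\Sigma^1_s M_{i-1,j} \simeq M_{i,j} \qquad (1 \leq i \leq j).
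\end{equation}

\subsection{Non-geometric motivic spheres}
\label{ss:nongeometric}
The spheres with $i > j$ were excluded in \cite{ADF} by means of motivic cohomology. The spheres $\gm{j}$ cannot be excluded by any stable invariant, since $M_{0,j}$ has the same suspension. We use instead the fact that they are discrete.

\begin{prop}
\label{prop:discrete}
If $k$ is a ring and $j \geq 2$, then $\gm{j}$ has no smooth model over $k$.
\end{prop}

\begin{proof}
We may assume that $k$ is an algebraically closed field. If $U \in \Sm_k$ is connected and non-empty, hence integral, let $\mathcal{G}(U)$ be the set of $j$-tuples of units on $U$, with all tuples that have an entry equal to $1$ identified to a single element $\ast$. For general $U$, take the product over the connected components. There is an evident map of presheaves $\gm{j} \to \mathcal{G}$. It is bijective on connected schemes, and so is a Nisnevich local isomorphism.

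We claim that $\mathcal{G}$ is a Nisnevich sheaf. It suffices to consider a covering $\{U_a \to U\}$ in which $U$ and all $U_a$ are connected and non-empty. An \'etale map between such schemes is dominant, so pullback along it is injective on units. Pullback on $\mathcal{G}$ is therefore injective as well, and sends no element other than $\ast$ to $\ast$. Moreover, each $U_a \times_U U_b$ is non-empty. Hence a compatible family of sections either consists entirely of the elements $\ast$, or consists of tuples of units that agree on overlaps. In both cases it glues uniquely.

Since $\O(U \times \aone)^\times = \O(U)^\times$ for smooth $U$, the sheaves of sets $\mathcal{G}$ and $\Gm$ are $\aone$-invariant, hence $\aone$-local. Morphisms in $\ho{k}$ from a presheaf of sets to either of them are thus just morphisms of presheaves. In particular, a morphism $\gm{j} \to \Gm$ in $\ho{k}$ is a unit $\lambda t_1^{m_1} \cdots t_j^{m_j}$ on the torus $(\Gm)^j$ that is constant on the union of the subtori $t_l = 1$. Restricting to $t_1 = 1$ and to $t_2 = 1$ shows that all $m_l$ vanish. So all such morphisms are constant.

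Suppose that $s: X \to \mathcal{G}$ is an isomorphism in $\ho{k}$ with $X \in \Sm_k$. By the previous paragraph, $k^\times \to \O(X)^\times$ is bijective. Hence $X$ is connected and non-empty, and the section $s \in \mathcal{G}(X)$ is represented by a tuple of constants. The isomorphism $s$ therefore factors through $\Spec k$. It follows that $\operatorname{Hom}_{\ho{k}}(\Spec k,\mathcal{G}) = \mathcal{G}(k)$ has one element. But $\mathcal{G}(k)$ is infinite.
\end{proof}

\begin{thm}
\label{thm:classification}
Let $k$ be a ring and $i,j \geq 0$. The following are equivalent:
\begin{enumerate}[noitemsep,topsep=1pt]
\item $S^i_s \wedge \gm{j}$ is isomorphic in $\ho{k}$ to a smooth $k$-scheme;
\item $S^i_s \wedge \gm{j}$ is isomorphic in $\hop{k}$ to a pointed smooth hypersurface in an affine space;
\item $1 \leq i \leq j$, or $i = 0$ and $j \leq 1$.
\end{enumerate}
\end{thm}

\begin{proof}
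Theorem \ref{thm:main}, together with $M_{0,0} = S^0_s$ and $M_{0,1} \cong \Gm$, shows that (3) implies (2). Clearly (2) implies (1). If (3) fails, then either $i = 0$ and $j \geq 2$, or $i > j$. In the first case (1) fails by Proposition \ref{prop:discrete}. In the second it fails by \cite[Proposition 2.3.1]{ADF}: over an algebraically closed field the sphere has a non-zero class in $H^{i+j,j}(-,\Z)$, while $H^{p,q}(-,\Z)$ vanishes on smooth schemes for $p > 2q$ \cite[Theorem 19.3]{MVW}.
\end{proof}

For $p,q \in \Z$, write $S^{p,q} = S^{p-q}_s \wedge \gm{q} \in \SH(k)$.

\begin{cor}
\label{cor:stable}
Let $k$ be a ring. There is a pointed smooth $k$-scheme $X$ with $\Sigma^\infty X \cong S^{p,q}$ in $\SH(k)$ if and only if $0 \leq q \leq p \leq 2q$.
\end{cor}

\begin{proof}
If the inequalities hold, take $X = M_{p-q,q}$. For the converse, assume that $k$ is an algebraically closed field. The group $H^{p,q}(X,\Z)$ contains a copy of $\Z$, which forces $q \geq 0$ and $p \leq 2q$. By Morel's stable connectivity theorem \cite{MStable}, every map $S^{a,b} \to \Sigma^\infty X$ with $a < b$ is zero. As $S^{p,q}$ is non-zero, we must have $p \geq q$.
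\end{proof}

\subsubsection*{The dimension of a model}
Let $F$ be a field with algebraic closure $\bar{F}$, let $\ell$ be a prime invertible in $F$, and put $\Lambda = \Z/\ell^n$. The functor $U \mapsto R\Gamma_{\text{\'et}}(U_{\bar{F}},\Lambda)$ on $\Sm_F$, with its Galois action, is $\aone$-invariant and satisfies Nisnevich descent. It therefore extends to $\ho{F}$, taking homotopy colimits to homotopy limits. The suspension isomorphism and the K\"unneth formula give
\begin{equation}
\label{eqn:etale}
\tilde{H}^r_{\text{\'et}}\big((S^i_s \wedge \gm{j})_{\bar{F}},\Lambda\big) \cong \begin{cases} \Lambda(-j) & \text{if } r = i+j, \\ 0 & \text{otherwise.} \end{cases}
\end{equation}

\begin{prop}
\label{prop:dimension}
If $X$ is a smooth affine model of $S^i_s \wedge \gm{j}$ over a ring $k$, then every fiber of $X \to \Spec k$ has dimension at least $i+j$.
\end{prop}

\begin{proof}
We may assume that $k$ is an algebraically closed field. By \eqref{eqn:etale}, $H^{i+j}_{\text{\'et}}(X,\Z/\ell) \neq 0$. Artin's vanishing theorem \cite[Theorem VI.7.2]{Milne} says that an affine variety over such a field has no $\Z/\ell$-cohomology in degrees above its dimension.
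\end{proof}

The example of $\A^j \setminus 0$ shows that affineness is needed here. We do not know the answer to the following question in general.

\begin{question}
For $1 \leq i \leq j$, what is the least dimension of a smooth, not necessarily affine, model of $S^i_s \wedge \gm{j}$?
\end{question}

\section{Smash products with smooth affine schemes}
\label{s:smash}
In this section we prove Theorem \ref{thmintro:smash}. Corollary \ref{cor:iterate} applies to any admissible pair, so the task in Subsection \ref{ss:existence} is to find one whose hypersurface is a suspension of a given scheme. Subsection \ref{ss:pointcount} gives an obstruction over finite fields.

\subsection{Construction of models}
\label{ss:existence}
We first recall a standard reduction to complete intersections.

\begin{lem}
\label{lem:ci}
If $(X,x)$ is a pointed smooth affine $k$-scheme, then there is a transverse tuple $g$ on some $\A^N$, with $g(0) = 0$, such that $(X,x) \simeq (V(g),0)$.
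\end{lem}

\begin{proof}
Choose a closed immersion $X \subset \A^n$ with ideal $I$. The vector bundle $X' := \Spec \operatorname{Sym}(I/I^2)$ over $X$, pointed by the zero vector over $x$, is equivalent to $X$. The module $\Omega_{X'/k}$ is isomorphic to the pullback of $\Omega_{X/k} \oplus I/I^2$, so it is free of rank $n$. Choose a closed immersion $X' \subset \A^r$ and compose it with a linear inclusion $\A^r \subset \A^{r+n}$. If $J$ is the ideal of $X'$ in $\A^{r+n}$, then $J/J^2$ is the direct sum of the conormal module of $X' \subset \A^r$ and a free module of rank $n$. It is therefore free of rank $r$.

Let $g_1,\ldots,g_r \in J$ lift a basis. By Nakayama's lemma there is $h \in 1 + J$ with $hJ \subset \langle g_1,\ldots,g_r \rangle$. With $u$ a new variable, it follows that $X' \cong V(g_1,\ldots,g_r,hu-1) \subset \A^{r+n+1}$. This tuple is transverse, since the $dg_l$ are independent along $X'$ and $\partial(hu-1)/\partial u = h$ equals $1$ there. Finally, translate the base-point to the origin.
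\end{proof}

\begin{thm}
\label{thm:smash}
Let $k$ be a ring and $X$ a pointed smooth affine $k$-scheme. There is an integer $c$ such that $S^i_s \wedge \gm{j} \wedge X$ has a pointed smooth affine model whenever $c \leq i \leq j$. If $c \leq i < j$, the model can be taken to be a hypersurface in an affine space.
\end{thm}

\begin{proof}
We may assume that $k$ is a finitely generated $\Z$-algebra and, by Lemma \ref{lem:ci}, that $X = V(g_1,\ldots,g_m) \subset \A^N$ for a transverse tuple $g$ vanishing at the origin. We show that $c = m+2$ works. The case $i = j$ is \cite[Theorem 4]{ADO}, and follows here by iterating Lemma \ref{lem:suspension}. For $i < j$ we proceed in three steps.

{\em Step 1.} On the affine space $W$ with coordinates $(z_1,\ldots,z_N,w_1,\ldots,w_m,t)$, put $G_l = g_l - (1+t)w_l$. By Lemma \ref{lem:suspension} with $t_0 = 1$, the tuple $G$ is transverse and $V(G) \simeq T \wedge X$. The tuple $(G,t)$ is transverse too, and $V(G,t)$ is the graph of $g$, so it is isomorphic to $\A^N$.

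{\em Step 2.} On $W \times \A^m$, with new coordinates $u_1,\ldots,u_m$, put $H = t + \sum_l u_lG_l$. At a point of $V(H)$ where some $G_l$ is non-zero, $\partial H/\partial u_l \neq 0$. At any other point of $V(H)$ we have $G = 0$ and $t = 0$, and $dH = dt + \sum_l u_l\,dG_l$; there $dH,dG_1,\ldots,dG_m$ are independent. Thus $H$ is transverse, and $G$ is transverse on $V(H)$.

Let $\pi: V(H) \to W$ be the projection. Over the open subscheme $G_l \neq 0$ we can solve for $u_l$. Hence over $W \setminus V(G)$ the map $\pi$ is Zariski locally trivial with fiber $\A^{m-1}$, and so is an $\aone$-weak equivalence. The preimage of $V(G)$ is $V(G,t) \times \A^m$, an affine space. Lemma \ref{lem:comparison} and \eqref{eqn:cones} give
\[
\Sigma^1_s V(H) \simeq T^{\wedge m} \wedge V(G) \simeq T^{\wedge (m+1)} \wedge X.
\]

{\em Step 3.} Introduce two more variables $a,b$ and put $f = H - (1+a)b$. By Lemma \ref{lem:suspension}, $f$ is transverse and
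\[
V(f) \simeq T \wedge V(H) \simeq \Gm \wedge \Sigma^1_s V(H) \simeq S^{m+1}_s \wedge \gm{(m+2)} \wedge X.
\]
The pair $(f,a)$ is transverse because $\partial f/\partial b = -1$ where $a = 0$. Its zero scheme is the graph of $H$, an affine space. So $(f,a)$ is admissible. For all $e \geq 1$ and $n \geq 0$, Corollary \ref{cor:iterate}(2) now provides a smooth hypersurface equivalent to
\[
S^{e+m+1}_s \wedge \gm{(e+n+m+2)} \wedge X.
\]
Take $e = i-m-1$ and $n = j-i-1$.
\end{proof}

\subsection{An obstruction over finite fields}
\label{ss:pointcount}
Taking $j = i+1$ in the next result shows that, over $\Z$ or a finite field, no single $c$ in Theorem \ref{thm:smash} works for all $X$.

\begin{prop}
\label{prop:pointcount}
Let $k$ be a ring admitting a homomorphism to a finite field $\F_q$. Suppose that $i+j$ is odd and $m > q^j$, and let $X$ be the disjoint union of $m+1$ copies of $\Spec k$, pointed by one of them. Then $S^i_s \wedge \gm{j} \wedge X$ has no smooth model over $k$.
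\end{prop}

\begin{proof}
We may assume that $k = \F_q$. The space in question is a wedge of $m$ copies of $S^i_s \wedge \gm{j}$. Suppose that $Y$ is a smooth model. Passing to the limit in \eqref{eqn:etale}, the $\ell$-adic cohomology of $Y_{\bar{k}}$ is $\Q_\ell$ in degree $0$, is $\Q_\ell(-j)^{\oplus m}$ in degree $i+j$, and vanishes otherwise. In particular $Y$ is geometrically connected, say of dimension $d$. Poincar\'e duality and the Grothendieck--Lefschetz trace formula \cite[Chapter VI, \S\S 11--13]{Milne} give
\[
\#Y(\F_q) = q^d - mq^{d-j} < 0,
\]
which is absurd.
\end{proof}

The argument says nothing about algebraically closed fields, where we leave the following open.

\begin{question}
If $k$ is an algebraically closed field, can one take $c = 1$ in \textup{Theorem \ref{thm:smash}} for every $X$?
\end{question}

\section{Polynomial maps and vector bundles on algebraic spheres}
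\label{s:applications}
Affine representability theorems translate $\aone$-homotopy classes of maps out of a smooth affine scheme into algebra. The sources to which they apply now include every sphere with $1 \leq i \leq j$, and we record two consequences. Throughout this section $k$ is an infinite perfect field, and $[-,-]_{\bullet}$ denotes morphisms in $\hop{k}$.

\subsection{Polynomial representatives of homotopy classes}
Two morphisms of schemes $X \to Y$ are {\em naively homotopic} if they are joined by a finite chain of morphisms $X \times \aone \to Y$.

\begin{cor}
If $1 \leq i \leq j$ and $n \geq 4$, then $[S^i_s \wedge \gm{j},Q_n]_{\bullet}$ is in bijection with the set of naive homotopy classes of morphisms of $k$-schemes $M_{i,j} \to Q_n$.
\end{cor}

\begin{proof}
For a smooth affine $k$-scheme $X$, naive homotopy classes of morphisms $X \to Q_n$ correspond bijectively to morphisms in $\ho{k}$. This is \cite[Theorem 4.2.1]{AHWII} for odd $n$ and \cite[Theorem 2]{Asok} for even $n$. For $n \geq 4$, the quadric $Q_n$ is a double simplicial suspension, so it is $\aone$-$1$-connected by Morel's connectivity theorem \cite[Theorem 6.38]{MField}. Free and pointed classes of maps to $Q_n$ therefore agree \cite[Lemma 2.1]{AF}. Now take $X = M_{i,j}$ and apply Theorem \ref{thm:main}.
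\end{proof}

\subsection{Clutching functions}
Suppose $Y$ is a pointed smooth affine scheme and $X$ is a smooth affine model of $\Sigma^1_s Y$. The abstract clutching theorem \cite[Lemma 4.1.5 and Theorem 4.1.6]{ADF} identifies three sets: isomorphism classes of $SL_r$-torsors on $X$, pointed naive homotopy classes of pointed morphisms $Y \to SL_r$, and $[Y,SL_r]_{\bullet}$. The equivalences \eqref{eqn:series} supply new pairs $(Y,X)$.

\begin{cor}
Let $1 \leq i \leq j$ and $r \geq 2$.
\begin{enumerate}[noitemsep,topsep=1pt]
\item Isomorphism classes of $SL_r$-torsors on $M_{i,j}$ are in bijection with pointed naive homotopy classes of pointed morphisms $M_{i-1,j} \to SL_r$.
\item If $j \geq 3$, isomorphism classes of $SL_2$-torsors on $M_{2,j}$ are in bijection with the Witt group $W(k)$. The non-zero elements give rank $2$ vector bundles that are stably trivial but not trivial.
\end{enumerate}
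\end{cor}

\begin{proof}
Point (1) follows from \eqref{eqn:series} and the theorem just recalled. For Point (2), the torsors are classified by $[S^1_s \wedge \gm{j},SL_2]_{\bullet}$. The $\aone$-fundamental sheaf of $SL_2 \simeq \A^2 \setminus 0$ is $\K^{MW}_2$ \cite[Theorem 6.40]{MField}. By \cite[Theorem 6.13]{MField}, the set in question is the group of sections of its $j$-fold contraction, namely $\K^{MW}_{2-j}(k) \cong W(k)$.

An $SL_2$-torsor whose associated vector bundle is trivial is itself trivial, because any orientation of a free module can be made standard by rescaling a basis vector. Finally, representability of algebraic K-theory \cite[\S 4 Theorem 3.13]{MV} and Theorem \ref{thm:main} give $\tilde{K}_0(M_{2,j}) \cong K_{2-j}(k) = 0$. Since $M_{2,j}$ is affine, every vector bundle on it is stably trivial.
\end{proof}

\end{document}
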